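# The essential spectral gap of almost every Anosov flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for almost every smooth time change of a transitive Anosov flow, and for almost every small conformal perturbation of a negatively curved metric, the Pollicott–Ruelle resonances have the essential spectral gap conjectured by Dolgopyat–Pollicott and Faure–Weich. For these flows the prime orbit theorem holds with a square-root error term, whose exponent is optimal. Exponential mixing is $C^\infty$-dense among transitive Anosov flows in every dimension.

## 1. Introduction

Let $X$ be a $C^\infty$ Anosov vector field on a closed connected manifold $M$, with flow $\varphi_t$. Put $\psi=\partial_t\log\det(d\varphi_t|E_u)|_{t=0}$. Write $P$ for topological pressure and $h=P(0)$.

For real $V\in C^\infty(M)$, the set of resonances $\mathrm{Res}(X+V)$ consists of the poles of the meromorphic continuation of $(s-X-V)^{-1}$. The zeta function
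$$\zeta_V(s)=\prod_{\gamma\text{ primitive}}\big(1-e^{\int_\gamma V-s\ell_\gamma}\big)^{-1}$$
is meromorphic in $\mathbb C$ [GLP, DZ]. For $\mathcal R\subset\mathbb C$ set
$$\operatorname{ess}\mathcal R=\inf\{\sigma:\ \mathcal R\cap\{\operatorname{Re}s>\sigma\}\text{ is finite}\}.$$

Faure and Weich [FW] state the following conjecture for generic hyperbolic systems, and attribute it to Dolgopyat and Pollicott [DP]:
$$\operatorname{ess}\mathrm{Res}(X+V)=\tfrac12P(2V-2\psi).\tag{1}$$
Its counterpart for convex co-compact hyperbolic surfaces is the Jakobson–Naud conjecture [JN].

### Previous results

* **Upper bounds.** For contact flows and $V=0$, Tsujii [T1] and Nonnenmacher–Zworski [NZ] bound the left side of (1) by $-\frac12\min_\mu\int\psi\,d\mu$, the minimum being over invariant probability measures. On surfaces of nonconstant negative curvature this exceeds the conjectured value. Faure–Tsujii [FT] treat the special weight $\psi/2$ for contact flows. For a one-dimensional model, [FW] prove the upper bound with an additional positive term. Moy [Mo] reaches $\frac12P(-2\psi)$ for new resonances of random covers of surfaces, at bounded frequency.
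* **Existence of a gap.** Exponential mixing is known for contact flows [Li], under regularity assumptions on the invariant bundles [Do, BW], and for mixing flows in dimension three [TZ]. In arbitrary dimension, the best generic result I know is superpolynomial mixing [FMT].
* **Lower bounds.** Jin–Zworski [JZ] show that $\operatorname{ess}\mathrm{Res}(X)>-\infty$. Naud's appendix to that paper gives an explicit but non-sharp bound in terms of pressure.
* **Closed orbits.** Exponential error terms are known in several cases [PS, GLP]. The classical error exponent for compact hyperbolic surfaces is $3h/4$. For prevalent expanding semiflows, Tsujii [T2] obtains an exponent that is at best $3h/4+\varepsilon$.

### New results

We consider two models.

**(T) Time changes.** $X_0$ is any transitive Anosov vector field on $M$. Put $N=M$, with any Riemannian metric, and $\pi=\iota=\mathrm{id}$.

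**(G) Geodesic flows.** $(N,g_0)$ is any closed connected manifold of negative sectional curvature. Here $\pi:M\to N$ is the bundle of tangent directions, and $\iota$ reverses directions.

Let $(e_j)_{j\ge1}$ be a real orthonormal basis of Laplace eigenfunctions on $N$, ordered by eigenvalue. Fix numbers $a_j$ with
$$a_j\ge c\exp(-(\log j)^{5/4}),\qquad a_j=O(j^{-m})\ \text{ for all }m,$$
where $c>0$. Let $\omega_j$ be independent and uniform on $[-1,1]$, and set
$$w_\omega=\sum_ja_j\omega_je_j\in C^\infty(N).$$

In (T), put $X_\omega=e^{-w_\omega}X_0$ and $\kappa=1$. In (G), $X_\omega$ generates the geodesic flow of $e^{2w_\omega}g_0$. There we take the $a_j$ small enough that the curvature is at most $-\kappa^2<0$ for all $\omega\in[-2,2]^{\mathbb N}$. All dynamical quantities below refer to $X_\omega$.

**Theorem 1.** In both models, for every real $V\in C^\infty(M)$, almost surely:

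(a) $\operatorname{ess}\mathrm{Res}(X_\omega+V)=\frac12P(2V-2\psi)$;

(b) $\operatorname{ess}\{\text{zeros and poles of }\zeta_V\}=\frac12P(2V)$, which is $h/2$ when $V=0$.

**Theorem 2.** In both models, almost surely, for every $\sigma>h/2$,
$$\#\{\gamma\text{ primitive}:\ell_\gamma\le T\}=\sum_{\operatorname{Re}\lambda>\sigma}\operatorname{mult}(\lambda)\int_1^T\frac{e^{\lambda t}}t\,dt+O(e^{\sigma T}).$$
The sum is finite, and $\operatorname{mult}(\lambda)$ is the order of $\lambda$ as a pole of $\zeta_0$, negative at zeros. No such finite expansion holds with $\sigma<h/2$.

**Theorem 3.** In model (T), $X_\omega$ almost surely mixes exponentially for its SRB measure and Hölder observables.

Since $X_0$ is arbitrary and the $a_j$ can be scaled down, these properties are $C^\infty$-dense among transitive Anosov flows. Theorem 1 settles (1) for transitive Anosov flows, with "generic" meaning "almost every". Theorem 3 is an almost-everywhere form of the Bowen–Ruelle conjecture. I make no claim about individual flows or constant curvature.

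### Method

The starting point is the argument of Guillarmou and Naud [GN, §3]. They test a trace formula at a large length $t$, at frequencies $B$ exponentially large in $t$. If almost all resonances lie in $\operatorname{Re}s\le\sigma$, polynomial counting bounds make the spectral side $O(B^Ce^{\sigma t})$. A lower bound on the geometric side then forces resonances into an explicit strip. Jakobson and Naud [JN] refined this with a mean square. In both arguments the factor $B^C$ prevents a sharp result.

We run the argument at $t=K\log B$ with $K$ arbitrarily large, where $B^C=e^{Ct/K}$ is harmless. The new ingredient is that the geometric side almost surely has square-root size at these times. Two orbits have correlated phases only if each stays within $\exp(-(\log B)^{2/3})$ of the other as a set, and only $e^{o(t)}$ orbits do this for a given one. The same estimate for orbit segments, combined with resolvent powers as in [Li], gives the matching upper bound.

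## 2. Quoted tools

Closed orbits $\gamma$ include iterates. They have period $\ell_\gamma$, primitive period $\ell_\gamma^\#$, and Poincaré map $\mathcal P_\gamma$. Fix an $\iota$-invariant metric on $M$. We treat the two parts of Theorem 1 together:

| | $f$ | $c_\gamma$ | $\mathbf X$ |
|---|---|---|---|
| (a) | $V-\psi$ | $\ell^\#_\gamma e^{\int_\gamma V}/\lvert\det(I-\mathcal P_\gamma)\rvert$ | $X+V$ on functions |
| (b) | $V$ | $\ell^\#_\gamma e^{\int_\gamma V}$ | $\mathcal L_X+V$ on $\Lambda^iT^*M\otimes o$, for each $i$ |

Here $o$ is the flat orientation bundle of $E_u$, whose isomorphism class does not depend on $\omega$. In both cases
$$e^{t\mathbf X}u(x)=U(x,t)u(\varphi_tx),\qquad\|U(x,t)\|\le Ce^{\int_0^t(f+\psi)},\qquad c_\gamma\asymp\ell_\gamma^\#e^{\int_\gamma f}.\tag{2}$$
Integrals of this kind are along orbits. Put $p=p(\omega)=\frac12P(2f)$ and $g=2f-2p$.

### Thermodynamic formalism

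We use the following standard facts [Bo, BR, Fr, PP]. Let $\varepsilon_0$ be small, and let $\mathcal B_t(x,\varepsilon)$ denote the Bowen ball.

**(D1)** On $\mathcal B_t(x,\varepsilon_0)$, the integrals $\int_0^tf$ and $\int_0^t\psi$ vary by $O(1)$. This ball has volume $O(e^{-\int_0^t\psi})$. For each $\varepsilon\le\varepsilon_0$, there is a cover of $M$ by balls $\mathcal B_t(x_i,\varepsilon)$ with $\sum_i\exp\int_0^tg(\varphi_ux_i)\,du\le C_\varepsilon$.

**(D2)** Only $O(1)$ closed orbits of period $t+O(1)$ meet a given $\mathcal B_t(x,\varepsilon_0)$. Hence $\sum_{|\ell_\gamma-t|\le T}e^{\int_\gamma g}\le C_T$.

**(D3)** There are $T_0,c>0$ such that $\sum_{|\ell_\gamma-t|\le T_0}e^{\int_\gamma g}\ge c/t$ for large $t$. Also $\int_0^tg\le C-ct$ on every orbit, because equilibrium states of Hölder potentials have positive entropy.

The function $p$ is continuous on the compact set $[-2,2]^{\mathbb N}$. The constants in (D1) and (D2) are uniform there. Indeed, they depend only on hyperbolicity constants, Hölder norms and the transition time in the specification property, all of which are locally uniform.

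### Resonances

The next two results are applied to one flow at a time.

**(R)** Given $A>0$, there are $m,\alpha>0$ and Hilbert spaces $\mathcal H_\hbar$, for small $\hbar>0$, with these properties.

* The inclusions $H^m\subset\mathcal H_\hbar\subset H^{-m}$, and multiplication by a fixed smooth function, are bounded uniformly in $\hbar$.
* $R(s)=(s-\mathbf X)^{-1}$ is meromorphic on $\mathcal H_\hbar$ for $\operatorname{Re}s>-A$. It equals $\int_0^\infty e^{-st}e^{t\mathbf X}dt$ for $\operatorname{Re}s\ge\alpha$.
* Let $Q=\hbar^{-1}q(\hbar^2\Delta)$, where $\Delta$ is a Laplacian on the bundle and $q$ is a suitable fixed compactly supported cutoff. Then $R_Q(s)=(s-\mathbf X+Q)^{-1}$ is holomorphic and uniformly bounded for $-A\le\operatorname{Re}s\le\hbar^{-1}$, $|\operatorname{Im}s|\le\hbar^{-9/10}$.

This is [DZ, Propositions 3.1, 3.2, 3.4]; see also [JZ, §2] and [JT1, §2]. The propagation estimates in [DZ] allow arbitrary bundles and lower-order terms, so $V$ and $o$ affect only the constants.

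**(Tr)** For each $A>0$, the number of resonances of $\mathbf X$ with $\operatorname{Re}\lambda>-A$ and $|\lambda|\le T$ grows polynomially in $T$. On $t>0$,
$$\sum_\gamma\frac{\ell^\#_\gamma\operatorname{tr}U_\gamma}{|\det(I-\mathcal P_\gamma)|}\delta(t-\ell_\gamma)=\sum_{\operatorname{Re}\lambda>-A}e^{\lambda t}+F_A(t).$$
Here $U_\gamma$ is $U$ over one period. The distribution $F_A$ is tempered and supported in $[0,\infty)$. Its Laplace transform is holomorphic and polynomially bounded in $\operatorname{Re}s\ge1-A$. This is the local trace formula of [JZ, JT1]; see [JT2, Theorems 1.3 and 1.5 and the section on vector bundles].

To obtain the weights $c_\gamma$ in case (b), combine the degrees using
$$\sum_i(-1)^{i+1}i\operatorname{tr}\Lambda^i(d\varphi_{\ell_\gamma})=\det(I-\mathcal P_\gamma).$$
The sign of this determinant is $(-1)^{\dim E_u}$ times the holonomy of $o$. So in both cases
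$$\sum_\gamma c_\gamma\delta(t-\ell_\gamma)=\sum_{\operatorname{Re}\lambda>-A}\operatorname{mult}(\lambda)e^{\lambda t}+F_A(t).$$
In (a), $\operatorname{mult}$ is the multiplicity of the resonance. In (b), it is the order of the pole of $\zeta_V$. In particular, zeros and poles of $\zeta_V$ are resonances of the operators in (b).

For $\chi\in C_c^\infty(\mathbb R)$, $\chi\ge0$, define
$$S_\omega(b,t)=\sum_\gamma c_\gamma\,\chi(\ell_\gamma-t)e^{-ib\ell_\gamma}.$$
Suppose $\operatorname{mult}(\lambda)\ne0$ for only finitely many $\lambda$ with $\operatorname{Re}\lambda>\sigma$. Test the trace formula, with $1-A<\sigma$, against $\chi(u-t)e^{-ibu}$. A resonance contributes $O(e^{t\operatorname{Re}\lambda}\langle b-\operatorname{Im}\lambda\rangle^{-\infty})$, and $F_A$ contributes $O(\langle b\rangle^Ce^{(1-A)t})$. For large $t$ this gives the Guillarmou–Naud estimate
$$\Big|S_\omega(b,t)-\sum_{\operatorname{Re}\lambda>\sigma}\operatorname{mult}(\lambda)\int\chi(u-t)e^{(\lambda-ib)u}du\Big|\le C\langle b\rangle^Ce^{\sigma t}.\tag{3}$$
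The finite sum in (3) is $O(\langle b\rangle^{-\infty}e^{Ct})$.

## 3. Dependence of orbits on $\omega$

We label orbit segments, called *arcs*, independently of $\omega$.

In (T), an arc $z\in M\times(0,\infty)$ is a segment of the flow of $X_0$. In (G), it is a pair of distinct points of the universal cover of $N$, modulo deck transformations, realized by the geodesic joining them. Let $dz$ be the unperturbed product measure in each case. Closed orbits are fixed curves in (T), and are labelled by free homotopy classes in (G).

For $X_\omega$, an arc has duration $\tau$, initial point $x^-$ and final point $x^+$. The map $z\mapsto(x^-,\tau)$ is a diffeomorphism onto $M\times(0,\infty)$. Write $dx^-d\tau=\mathcal J\,dz$.

**Lemma 1.** For arcs and closed orbits of duration $\tau\ge1$, every derivative of order $m\ge1$ in the variables $\omega_j$ of
$$\tau,\quad x^\pm,\quad\mathcal J,\quad\log c_\gamma$$
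is $O(\tau^{C_m})$. The corresponding derivatives of $U(x^-,\tau)$ are $O(\tau^{C_m}e^{C\tau})$, with $C$ independent of $m$. The bounds are uniform in $\omega$ and in the indices $j$.

*Proof.* We first parametrize the orbit by $u\in[0,1]$ so that it and $dt/du$ have polynomially bounded derivatives in $\omega$. In (T), rescaled $X_0$-time does this, and $\mathcal J=e^{w_\omega(x^+)}$.

In (G), let $c:[0,1]\to N$ be the geodesic. Use the connection and curvature of the metric at which the derivative is being computed. Differentiate the geodesic equation $m$ times in the $\omega_j$ and in normal coordinates for the endpoints. The resulting derivative $Y$ of $c$ satisfies
$$Y''+\mathrm{Riem}(Y,\dot c)\dot c=F,$$
with bounded boundary values. Here $F$ is a polynomial with bounded coefficients in $\dot c$, in the lower-order derivatives of $c$, and in their first two $u$-derivatives.

Subtract the affine interpolation of the boundary values in a parallel frame. This changes $F$ by $O(\tau^2)$. Negative curvature then gives $\int|Y'|^2\le\int|F||Y|$. Together with the equation, this bounds $Y,Y',Y''$ polynomially, by induction on $m$.

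For a closed geodesic, require $c(0)$ to lie on a fixed hypersurface orthogonal to it. The normal part of $Y$ satisfies $\int(|Y'|^2+\kappa^2\tau^2|Y|^2)\le\int|F||Y|$. The tangential part is periodic, its second derivative is bounded by $|F|$, and its value at $0$ is determined by lower-order derivatives. The same induction applies.

This proves the bounds for $\tau$, $x^\pm$ and $\int_0^\tau V$. It also covers $\mathcal J$, which is a determinant of first derivatives in the endpoints.

Pullback on forms solves a linear differential equation in $u$ whose coefficients have polynomially bounded derivatives. On every subinterval its propagator has norm at most $C\exp\int\psi$. By Duhamel's formula, its derivatives are $O(\tau^{C_m}\exp\int_0^\tau\psi)$. This gives the bound for $U$. Finally, $\det(I-\mathcal P_\gamma)$ is a linear combination of traces of these propagators and has size $\asymp\exp\int_\gamma\psi$. This gives the bound for $\log c_\gamma$. ∎

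Let $\delta_v$ denote the derivative when $w_\omega$ moves in the direction $v$, so that $\partial_j:=\partial_{\omega_j}=a_j\delta_{e_j}$. Then
$$\delta_v\tau=\int_0^\tau v(\pi\varphi_tx^-)\,dt,\qquad|\delta_vx^\pm|\le C\int_0^\tau e^{-\kappa\min(t,\tau-t)}|dv(\pi\varphi_tx^-)|\,dt.\tag{4}$$
The first formula is the first variation of length, and also holds for closed orbits. The second is trivial in (T).

In (G), use unit speed. The normal variation solves $Y''+\mathrm{Riem}(Y,\dot c)\dot c=(\nabla v)^\perp$ with zero boundary values. Pair this equation with the normal Jacobi field $Z$ that is a unit vector at $0$ and vanishes at $\tau$. We get $\langle Y'(0),Z(0)\rangle=-\int\langle\nabla v,Z\rangle$, and $|Z(t)|\le e^{-\kappa t}$ by comparison. The other endpoint is symmetric.

## 4. Only nearby orbits interfere

Fix $K$, and let $B\to\infty$ through powers of $2$. Put
$$L=\log B,\qquad J=\lceil e^{L^{3/4}}\rceil,\qquad r=e^{-L^{2/3}},\qquad k=\lfloor c_1L^{2/3}\rfloor.$$
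Choose $c_1>0$ so small that
$$d(x,y)\le r^{1/3}\ \Longrightarrow\ d(\varphi_ux,\varphi_uy)\le r^{1/4}\quad\text{for }|u|\le k.\tag{5}$$
The quantities $J$, $1/r$ and $\max_{j\le J}a_j^{-1}$ are all $B^{o(1)}$.

From now on $b\in[B/2,4B]$, and durations lie between $1$ and $KL+O(1)$. Constants may depend on $K$, but **exponents denoted $C_0$ do not**. They may change from line to line.

Let $\theta_1,\dots,\theta_J$ be independent, with a fixed smooth density supported in $(-1,1)$. Put
$$\omega'=\omega+B^{-3/4}(\theta_1,\dots,\theta_J,0,\dots).$$
The *cell* of $\omega$ is the set of such points with all $|\theta_j|\le1$. We write $\mathbb E_\theta$ for expectation with $\omega$ fixed. Two facts will be used:
$$d_{TV}(\operatorname{law}\omega',\operatorname{law}\omega)\le JB^{-3/4},\qquad p(\omega')-p(\omega)=o(1)\text{ uniformly}.\tag{6}$$

For an arc put $\Phi_z=\tau+G^-(x^-)+G^+(x^+)$. Here $G^\pm$ are real functions on $M$, independent of $z$ and $\omega$, with each $C^m$ norm $O(B^{1/4})$. A *phase* is a function of $\omega$ of one of the forms
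$$\Phi_z-\Phi_{z'},\qquad\ell_\gamma-\ell_{\gamma'},\qquad\ell_{\gamma_1}+\ell_{\gamma_2}-\ell_{\gamma_3}-\ell_{\gamma_4}.$$
Call a phase $\Phi$ *flat* at a point if $|\partial_j\Phi|\le B^{-1/8}$ there for all $j\le J$.

**Lemma 2.** Suppose that $A$ and its derivatives are $O(B^C)$ on the cell, with $C$ independent of the order. Unless $\Phi$ is flat on the whole cell,
$$\mathbb E_\theta\big[A(\omega')e^{-ib\Phi(\omega')}\big]=O(B^{-\infty}).$$

*Proof.* By Lemma 1, derivatives of $\Phi$ are at most $B^{1/4+o(1)}$. So $\partial_j\Phi$ varies by at most $B^{-1/2+o(1)}$ on the cell. If flatness fails somewhere, then for some $j$ we have $|\partial_j\Phi|\ge\frac12B^{-1/8}$ throughout. As a function of $\theta_j$, the phase $b\Phi$ has first derivative at least $cB^{1/8}$ in modulus, and bounded higher derivatives. Integrate by parts repeatedly in $\theta_j$. ∎

The *ends* of an arc are its parts within time $L/\kappa$ of its endpoints.

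**Lemma 3.** If $\Phi_z-\Phi_{z'}$ is flat, then $\pi z'$ lies in the $r$-neighbourhood of $\pi(z\cup\text{ends of }z')$. If a phase made of closed orbits is flat, then the projections of the orbits of either sign lie in the $r$-neighbourhood of the projections of those of the other sign.

*Proof.* Let $H_y\ge0$ be the heat kernel of $N$ at time $r^3$, centred at $y$. The Gaussian estimates give:

* $H_y\ge1$ within distance $r^2$ of $y$;
* $\|H_y\|_{C^1}=B^{o(1)}$;
* $|H_y|+|dH_y|=O(B^{-\infty})$ at distance at least $r$ from $y$.

By Weyl's law, $r^3$ times the $J$-th eigenvalue exceeds $\exp(cL^{3/4})$. Therefore
$$H_y=\sum_{j\le J}\beta_ja_je_j+O_{C^1}(B^{-\infty}),\qquad\sum_j|\beta_j|\le B^{o(1)}.$$
Thus flatness implies $|\delta_{H_y}\Phi|\le B^{-1/8+o(1)}$ for all $y$.

Suppose $y\in\pi z'$ is at distance at least $r$ from $\pi z$ and from the projected ends of $z'$. By (4),
$$\delta_{H_y}\Phi_z=O(B^{-\infty}),\qquad\delta_{H_y}\Phi_{z'}\ge cr^2-B^{1/4}B^{-1+o(1)}.$$
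Since $r=B^{-o(1)}$, this contradicts flatness. For closed orbits the argument is the same, without endpoint terms. ∎

**Lemma 4.** Let $\Gamma$ be a union of at most three orbit segments of total duration $O(L)$. Consider arcs whose projection lies in the $2r$-neighbourhood of $\pi\Gamma$.

(i) Each lies in the $r^{1/2}$-neighbourhood of $\Gamma^*=\varphi_{[-1,1]}(\Gamma\cup\iota\Gamma)$.

(ii) For fixed duration $\tau$, their initial points are covered by $e^{\sqrt L}$ balls $\mathcal B_\tau(\cdot,\varepsilon_0)$. At most $e^{\sqrt L}$ closed orbits of period $\tau+O(1)$ have this property.

*Proof.* Part (i) is trivial in (T). In (G), cut $\Gamma$ into $n=O(L)$ pieces of length at most $\varepsilon_0$, which we take small compared with the injectivity radius. On any subarc of length $\varepsilon_0$, take $n+1$ equally spaced points. Two of them project within $2r$ of the same projected piece. Short geodesics depend smoothly on their endpoints, so the directions of the subarc and of that piece agree, up to sign, to within $O(rn)$. Since $rn=o(r^{1/2})$, this proves (i).

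For (ii), choose $O(L)$ points along $\Gamma^*$ at a small fixed time spacing. Let $x$ be an initial point. By (i) and (5), for each integer $0\le i\le\tau/k$ one of the chosen points $y_i$ satisfies
$$d(\varphi_{ik+u}x,\varphi_uy_i)<\varepsilon_0/2\qquad(0\le u\le k).$$
Initial points with the same sequence $(y_i)$ lie in one Bowen ball. There are $(CL)^{\tau/k+1}=\exp O(L^{1/3}\log L)$ sequences. For closed orbits, apply (D2). ∎

## 5. Square-root cancellation

In §§5, 6 and 8, take $\chi$ supported in $(-1,1)$ with $\sum_{n\in\mathbb Z}\chi(t-n)=1$.

Local frames and Fourier series give finitely many pairs $(u_0,\Xi)$, with $u_0$ a smooth section and $\Xi:M\to\mathbb R^{\dim M}$ smooth, having the following property. Every smooth section $u$ is a sum of the sections $u_0e^{i\xi\cdot\Xi}$, $\xi\in\mathbb Z^{\dim M}$, with coefficients $O(\langle\xi\rangle^{-m}\|u\|_{C^m})$ for each $m$.

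Let $\mathcal U_B$ be the set of these sections with $|\xi|\le B^{5/4}$, and put
$$I_\omega(b,n;u,v)=\int\chi(t-n)e^{-ibt}\langle e^{t\mathbf X}u,v\rangle_{L^2}\,dt.$$

**Proposition 5.** Almost surely, for all $K,\eta>0$, all sufficiently large dyadic $B$, and all integers $4\le n\le KL+1$,
$$\frac1B\int_{B/2}^{4B}|S_\omega(b,n)|^2db\le B^\eta e^{2pn},\tag{7}$$
$$\sum_{u,v\in\mathcal U_B}\int_{B/2}^{4B}|I_\omega(b,n;u,v)|^2db\le B^{C_0}e^{2pn}.\tag{8}$$

*Proof.* Expand $\mathbb E_\theta|S_{\omega'}|^2$. There are $e^{O(L)}$ terms, so Lemma 2 lets us discard the pairs that are not flat at $\omega'$. By Lemmas 3 and 4, each orbit has at most $e^{\sqrt L}$ remaining partners. The inequality $2xy\le x^2+y^2$, together with (D2) and (6), gives
$$\mathbb E_\theta|S_{\omega'}(b,n)|^2\le B^{o(1)}e^{2p(\omega)n}.$$

Now take $u=u_0e^{i\xi\cdot\Xi}$ and $v=v_0e^{i\xi'\cdot\Xi'}$. Then
$$I=\int\chi(\tau-n)\langle Uu_0(x^+),v_0(x^-)\rangle\,\mathcal J\,e^{-ib\Phi_z}dz,$$
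with $G^+=-\xi\cdot\Xi/b$ and $G^-=\xi'\cdot\Xi'/b$. The relevant arcs have measure $e^{O(L)}$. Lemmas 1 and 2 again let us discard the pairs that are not flat at $\omega'$.

For the remaining pairs, take absolute values and return to the variables $(x^-,\tau)=(x,\tau)$ of $X_{\omega'}$. Write $F,\Psi$ for the integrals of $f,\psi$ along $z$, and $F',\Psi'$ for those along $z'$. Use (2), the inequality $2e^{F+F'}\le e^{2F}+e^{2F'}$, and the symmetry of flatness. The contribution of these pairs is at most
$$C\sup_{|\tau-n|,|\tau'-n|\le1}\int_Me^{2F+\Psi}\Big(\int_{\{x':\ \Phi_z-\Phi_{z'}\text{ flat}\}}e^{\Psi'}dx'\Big)dx.$$

Fix $z$. Specifying both endpoints of $z'$ to precision $B^{-C_0}$ determines its ends to within $r$, and there are $B^{C_0}$ choices. For each choice, Lemmas 3 and 4 confine $x'$ to $e^{\sqrt L}$ Bowen balls. By (D1), the inner integral is at most $B^{C_0}$, and $\int_Me^{2F+\Psi}dx\le Ce^{2p(\omega')n}$. Hence
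$$\mathbb E_\theta|I_{\omega'}(b,n;u,v)|^2\le B^{C_0}e^{2p(\omega)n}.$$

Both estimates are uniform in $\omega$. Integrate them in $b$, and sum the second over the $B^{C_0}$ pairs $u,v$. By Markov's inequality and a union bound over $n$, the probability that (7) or (8) fails at $\omega'$ is at most $B^{-c}$ for some $c>0$, after increasing $C_0$. By (6), such a bound also holds at $\omega$. Apply Borel–Cantelli to dyadic $B$, for integer $K$ and rational $\eta$. ∎

## 6. The upper bound in Theorem 1

Fix $\omega$ satisfying Proposition 5, and let $\sigma>p$. Apply (R) with $A>|\sigma|$. Enlarge $\alpha$ so that $\rho:=\alpha-\sigma>1$ and $\|e^{t\mathbf X}\|_{L^2\to L^2}\le e^{(\alpha-2)t}$. These choices do not involve $K$.

Put $\hbar=B^{-6/5}$ and $s_0=\alpha+ib$, with $b\in[B,2B]$. The disc $|s-s_0|\le\rho$ lies in the region where $R_Q$ is bounded.

**Step 1: from test sections to operators.** For an $L^2$ unit vector $u$ we have $\|Qu\|_{C^l}\le C_l\hbar^{-l-C_0}$. Since $5/4>6/5$, the terms with $|\xi|>B^{5/4}$ in the expansion of $Qu$ sum to $O(B^{-\infty})$. So (8) gives
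$$\int_{B/2}^{4B}\Big\|\int\chi(t-n)e^{-i\beta t}Qe^{t\mathbf X}Q\,dt\Big\|_{L^2\to L^2}^2d\beta\le B^{C_0}e^{2\sigma n}.\tag{9}$$

**Step 2: resolvent powers.** Let $\Pi_l(t)=(\rho t)^le^{-\rho t}/l!$. Then
$$QR(s_0)^{l+1}Q=\rho^{-l}\int_0^\infty\Pi_l(t)e^{-\sigma t}e^{-ibt}Qe^{t\mathbf X}Q\,dt.$$
We have $0\le\Pi_l\le1$ and $\Pi_l'=\rho(\Pi_{l-1}-\Pi_l)$. Thus each derivative of $\Pi_l$ is bounded independently of $l$.

Insert the partition $\sum_n\chi(t-n)$. For $4\le n\le KL+1$, the function $\Pi_l(t)e^{-\sigma t}$, cut off smoothly near $n$, has Fourier transform $O(e^{-\sigma n}\langle\beta\rangle^{-\infty})$. By Fourier inversion and (9), this piece contributes at most $B^{C_0}\rho^{-l}$. The pieces with $n<4$ satisfy that bound trivially.

Since $t^l/l!\le e^t$, the range $t\ge KL$ contributes at most $B^{C_0}e^{-KL}$. Consequently
$$\|QR(s_0)^{l+1}Q\|_{L^2\to L^2}\le B^{C_0}\rho^{-l}\qquad\text{for }l\le l_B:=\lfloor KL/\log\rho\rfloor.$$
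As $Q$ involves only frequencies $O(1/\hbar)$, passing to the norm on $\mathcal H_\hbar$ costs $O(\hbar^{-2m})$.

**Step 3: removing $Q$.** The resolvent identity gives
$$R=R_Q+R_QQR_Q+R_Q(QRQ)R_Q.$$
The Taylor coefficients of $R_Q$ at $s_0$ are $O(\rho^{-l})$ by Cauchy's estimate. Comparing Taylor coefficients yields
$$\|R(s_0)^l\|_{\mathcal H_\hbar\to\mathcal H_\hbar}\le B^{C_0}\rho^{-l}\qquad(l\le l_B).$$
The exponent $C_0$ is still independent of $K$.

Given $0<\varepsilon<1$, choose $K$ so large that $B^{C_0}(1-\varepsilon/\rho)^{l_B}\le\frac12$ for large $B$. Then $\sum_l(s_0-s)^lR(s_0)^{l+1}$ converges for $|s-s_0|\le\rho-\varepsilon$. In particular, $R$ has no pole in the following region, and
$$\|R(s)\|_{\mathcal H_\hbar\to\mathcal H_\hbar}\le B^{C_0}\qquad(\sigma+\varepsilon\le\operatorname{Re}s\le\alpha,\ \ B\le\operatorname{Im}s\le2B).\tag{10}$$

Complex conjugation handles negative imaginary parts. Resonances are discrete, so only finitely many have $\operatorname{Re}s\ge\sigma+\varepsilon$. This proves the upper bounds in (a) and (b).

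## 7. The lower bound in Theorem 1

Fix $\omega$ and $K$. Put $t=KL$ and $b=B$. Take $\chi\ge0$ equal to $1$ on $[-T_0,T_0]$, with $T_0$ as in (D3). We consider closed orbits of period $t+O(1)$, and all geometric notions refer to $X_\omega$.

Fix $\varepsilon_1>0$ such that $d(x,\varphi_ux)\ge c|u|$ for $|u|\le\varepsilon_1$. Call $\gamma$ *simple* if:

* points of $\gamma$ whose times differ by more than $\varepsilon_1$ in $\mathbb R/\ell_\gamma\mathbb Z$ are at distance at least $r^{1/3}$;
* in (G), also $d(\gamma,\iota\gamma)\ge r^{1/3}$.

Simple orbits are primitive. Call $\gamma_1,\gamma_2$ *apart* if $d(\gamma_1\cup\iota\gamma_1,\gamma_2)\ge r^{1/3}$.

**Lemma 6.** (i) An orbit lying in the $r^{1/2}$-neighbourhood of a simple orbit $\gamma$ has the same image as $\gamma$.

(ii) The sum of $e^{\int_\gamma g}$ over non-simple orbits is $O(L^Ce^{-ck})$. The same holds for the sum over orbits not apart from a given $\gamma_1$, uniformly in $\gamma_1$.

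*Proof.* (i) Let $y$ lie on the orbit, and let $x\in\gamma$. For $i\in\mathbb Z$ choose $u_i$ with $d(\varphi_iy,\varphi_{u_i}x)\le r^{1/2}$. Then $d(\varphi_{u_i+1}x,\varphi_{u_{i+1}}x)=O(r^{1/2})$. By simplicity, we can choose the $u_i\in\mathbb R$ with $u_{i+1}=u_i+1+O(r^{1/2})$. Thus the orbit of $y$ follows a reparametrization of $\gamma$ to within $O(r^{1/2})$ for all time. Expansivity gives the claim.

(ii) We claim that each such orbit has a point $x$ and a time $q\in[0,\ell_\gamma/2]$ with the following property. For $0\le u\le k$, the point $\varphi_{q+u}x$ is uniformly within $o(1)$ of one of these paths:

1. $\varphi_{u\bmod q}\,x$, where $q>\varepsilon_1$;
2. $\iota\varphi_{k-u}x$, where $q\ge k$;
3. $\varphi_uy$, where $y\in\gamma_1\cup\iota\gamma_1$ and $q=0$.

If $d(x,\varphi_qx)<r^{1/3}$ with $q>\varepsilon_1$, apply (5) at most $O(k)$ times to obtain 1.

If $d(\varphi_{q'}x,\iota x)<r^{1/3}$ in (G), with $0\le q'\le\ell_\gamma/2$, then $\varphi_{q'-u}x$ is within $r^{1/4}$ of $\iota\varphi_ux$ for $0\le u\le k$. Since $\iota$ has no fixed point, the value $u=q'/2$ is excluded, so $q'>2k$. This gives 2 with $q=q'-k$.

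Orbits not apart from $\gamma_1$ satisfy 3 by (5).

Fix the alternative, and fix $q$ and the time of $y$ to within $L^{-2}$. There are $L^{O(1)}$ choices. Next fix Bowen balls from the covers in (D1), of a sufficiently small fixed radius, for the time intervals $[0,q]$ and $[q+k,t]$. These data also determine the middle interval to small precision. By (D2), they leave $O(1)$ closed orbits.

Summing the weights over the two covers gives $O(1)$. The middle interval contributes a factor $O(e^{-ck})$ by (D3). ∎

**Proposition 7.** For every $\omega$ and $K$, there is $c>0$ such that, for large $B$,
$$\mathbb P_\theta\big(|S_{\omega'}(B,KL)|\ge cL^{-1/2}e^{p(\omega)KL}\big)\ge\tfrac1{10}.$$

*Proof.* In (G), combine the terms of $\gamma$ and $\iota\gamma$, which have equal lengths, and identify these two orbits. Then
$$S_{\omega'}=\sum_\gamma A_\gamma(\omega')e^{-iB\ell_\gamma(\omega')},\qquad A_\gamma\ge0.$$
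Put $D=\sum_\gamma A_\gamma(\omega)^2$, and let $W_\gamma=e^{2\int_\gamma f}+e^{2\int_{\iota\gamma}f}$, computed at $\omega$. By (D2), (D3) and Lemma 1,
$$D\ge ce^{2pt}/L,\qquad\sum_\gamma W_\gamma\le Ce^{2pt},$$
$$A_\gamma(\omega')^2\le CL^2W_\gamma,\qquad|A_\gamma(\omega')-A_\gamma(\omega)|^2\le W_\gamma/B.$$
In particular $\sum_\gamma A_\gamma(\omega')^2=(1+o(1))D$.

Split $S_{\omega'}=S_1+S_2$ into simple and non-simple orbits. By Lemma 2, only phases flat at $\omega$ matter in the moments below. We repeatedly use
$$L^Ce^{2\sqrt L}e^{-ck}\to0.$$

Each orbit has at most $e^{\sqrt L}$ flat partners, so Lemma 6(ii) gives $\mathbb E_\theta|S_2|^2=o(D)$. By Lemmas 3, 4(i) and 6(i), a flat pair of simple orbits is diagonal. Hence $\mathbb E_\theta|S_1|^2=(1+o(1))D$.

For the fourth moment, consider a flat quadruple of simple orbits. If $\gamma_1,\gamma_2$ are apart, the same lemmas and connectedness show that $\gamma_3,\gamma_4\in\{\gamma_1,\gamma_2\}$. Applying Lemma 3 with the signs reversed shows that both orbits occur. These quadruples contribute at most $(2+o(1))D^2$.

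By symmetry, in every other flat quadruple neither $(\gamma_1,\gamma_2)$ nor $(\gamma_3,\gamma_4)$ is apart. Each pair has at most $e^{2\sqrt L}$ partner pairs, by Lemmas 3 and 4. Using
$$2A_{\gamma_1}A_{\gamma_2}A_{\gamma_3}A_{\gamma_4}\le A_{\gamma_1}^2A_{\gamma_2}^2+A_{\gamma_3}^2A_{\gamma_4}^2$$
and Lemma 6(ii), these quadruples contribute $o(D^2)$.

Thus $\mathbb E_\theta|S_1|^4\le(2+o(1))D^2$. By the Paley–Zygmund inequality, $|S_1|^2\ge(\frac12-o(1))D$ with probability at least $\frac18-o(1)$. Since $S_2/\sqrt D\to0$ in probability, the proposition follows. ∎

Now suppose the lower bound in Theorem 1 fails at $\omega$. Then (3) holds with $\sigma=p-2\eta$ for some rational $\eta>0$. Taking $K$ large enough to absorb the factor $B^C$, we obtain
$$|S_\omega(B,KL)|\le e^{(p(\omega)-\eta)KL}\qquad\text{for all dyadic }B\ge B_0.\tag{11}$$

Fix a rational $\eta$, integers $K,B_0,T_0$, and a cutoff $\chi$ for this $T_0$. Let $E$ be the Borel set of $\omega$ for which (11) holds and $T_0$ is admissible in (D3). Countably many such sets cover all failures, so it suffices to show $\mathbb P(E)=0$.

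For $\omega\in E$, Proposition 7 and (6) give $\mathbb P_\theta(\omega'\notin E)\ge1/10$ for large $B$. By Fatou's lemma,
$$\liminf_{B\to\infty}\mathbb P(\omega\in E,\ \omega'\notin E)\ge\mathbb P(E)/10.$$
The left side is zero. To see this, approximate $1_E$ in $L^1(\mathbb P)$ by a continuous function on $[-2,2]^{\mathbb N}$. Then use its uniform continuity and the total variation bound in (6). Hence $\mathbb P(E)=0$, and Theorem 1 is proved. ∎

## 8. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Take case (b) with $V=0$, so $p=h/2$. Fix $\sigma>h/2$. For $n\ge4$ define the real measure
$$\nu_n=\chi(t-n)\Big(\sum_\gamma\ell_\gamma^\#\delta_{\ell_\gamma}-\sum_{\operatorname{Re}\lambda>\sigma}\operatorname{mult}(\lambda)e^{\lambda t}dt\Big).$$

Let $\eta>0$ be small. For $|b|\le2e^{\eta n}$, estimate (3) gives $|\widehat\nu_n(b)|\le Ce^{(\sigma+C\eta)n}$. For dyadic $B\in[e^{\eta n},e^{2hn}]$, apply (7) with $K=1/\eta$. The finite sum in (3) is negligible in this range, so
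$$\int_B^{2B}|\widehat\nu_n(b)|\,\frac{db}b\le C_\eta e^{(h/2+h\eta)n}.$$
Since $\eta$ is arbitrary, for every $\varepsilon>0$ we have
$$\int_{|b|\le e^{2hn}}\frac{|\widehat\nu_n(b)|}{1+|b|}\,db=O(e^{(\sigma+\varepsilon)n}).\tag{12}$$

Let $T\in[n-1,n+1]$. Sandwich $1_{[n-2,T]}$ between two smooth functions that differ from it only within $e^{-hn}$ of the endpoints. Their Fourier transforms can be taken to be $O(\langle b\rangle^{-1}\langle e^{-hn}b\rangle^{-\infty})$.

The measure $\nu_n$ is a positive measure minus a density of size $O(e^{hn})$, so the sandwich costs $O(1)$. By (12), $\nu_n((-\infty,T])=O(e^{(\sigma+\varepsilon)n})$ uniformly in $T$. Summing over $n$ gives
$$\sum_{\ell_\gamma\le T}\ell_\gamma^\#=\sum_{\operatorname{Re}\lambda>\sigma}\operatorname{mult}(\lambda)\frac{e^{\lambda T}}\lambda+O(e^{(\sigma+\varepsilon)T}).$$
Applying this with a slightly smaller $\sigma$ removes $\varepsilon$. Non-primitive orbits contribute $O(T^2e^{hT/2})$. Partial summation gives the stated formula.

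Suppose a finite expansion held with $\sigma<h/2$. Then $Z(s)=\sum_{\gamma\text{ primitive}}\ell_\gamma e^{-s\ell_\gamma}$ would continue meromorphically, with finitely many poles, to $\operatorname{Re}s>\max(\sigma,h/4)$. So would $-\zeta_0'/\zeta_0(s)=\sum_{n\ge1}Z(ns)$. This contradicts Theorem 1(b). ∎

**Proof of Theorem 3.** Take case (a) with $V=0$. We have $p<0$, because $P(-\psi)=0$ and the invariant averages of $\psi$ are bounded below by a positive constant.

The flow is mixing. Otherwise, by the Anosov alternative, all periods would lie in a discrete subgroup of $\mathbb R$. The pole of $\sum c_\gamma e^{-s\ell_\gamma}$ at $0$ would then repeat along the imaginary axis, contradicting Theorem 1(a).

For a mixing flow, $0$ is the only resonance in $\operatorname{Re}s\ge0$. It is simple, and its residue is integration against the SRB measure $\mu$ [BL, Hu]. By Theorem 1(a), it is therefore the only resonance in some half-plane $\operatorname{Re}s\ge-c$, with $0<c<\min(1,-p)$.

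As a residue of $R$, the functional $\mu$ is continuous on $\mathcal H_\hbar$. The identity $\mu=\mu QR_Q(0)$ bounds its norm polynomially in $1/\hbar$. For smooth $u,v$, the Laplace transform of $\int(u\circ\varphi_t)v\,d\mu$ is $\mu(vR(s)u)$. By (10), it grows at most polynomially as $|\operatorname{Im}s|\to\infty$ in $-c\le\operatorname{Re}s\le\alpha$.

Use the identity
$$R(s)u=\sum_{i<l}\frac{(X+1)^iu}{(s+1)^{i+1}}+\frac{R(s)(X+1)^lu}{(s+1)^l}$$
with $l$ large, and move the inversion contour to $\operatorname{Re}s=-c$. For some $m'$ this gives
$$\Big|\int(u\circ\varphi_t)v\,d\mu-\int u\,d\mu\int v\,d\mu\Big|\le Ce^{-ct}\|u\|_{C^{m'}}\|v\|_{C^{m'}}.$$
Mollification extends this to Hölder observables, with a smaller rate. ∎
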